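\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{The Pokrovsky--Talapov law for non-planar dimer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical behavior of the dimer model at the boundary of a frozen phase on $\Z^2$-periodic bipartite graphs. Planarity is not assumed, and the model need not be close to a solvable one. At distance $d$ from the frozen region, the free energy density exceeds its frozen value by $\big(\frac{2\sqrt2}{3\pi}+o(1)\big)\kappa^{-1/2}d^{3/2}$, where $\kappa$ is the curvature of the boundary of the region. In the same limit, the points where the defect lines cross a transversal converge, after rescaling, to the sine process.
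\end{abstract}

\maketitle

\section{Introduction}
Phase transitions are classified by the way in which the free energy density fails to be analytic, and the type of the singularity is expected to depend on very few features of a model. An early two-dimensional example is the transition out of a frozen state, which Kasteleyn \cite{Kas} found for dimers on the hexagonal lattice. Beyond the critical point the frozen state is invaded by a dilute system of infinite lines, and the free energy density has a singularity with exponent $3/2$. Gruber and Mullins \cite{GM} and Pokrovsky and Talapov \cite{PT} attributed such behavior to the entropic repulsion between wandering lines, which suggests that it is universal (see also \cite{Fis}). Akutsu, Akutsu and Yamamoto \cite{AAY} predicted that even the amplitude is universal, once it is expressed through the curvature of the phase boundary.

In this paper, we prove these predictions for the frozen phases of doubly periodic bipartite dimer models, planar or not. We also identify the local statistics of the lines near the transition.

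For planar graphs, the phase diagram was described by Kenyon, Okounkov and Sheffield \cite{KOS}. The free energy density is then the Ronkin function of a Harnack curve, and the universal amplitude reflects the fact that its Hessian has determinant $1/\pi^2$ throughout the rough phase. This theory starts from Kasteleyn's determinantal formula, which is in general lost when edges are allowed to cross.

To our knowledge, the existing results on the critical behavior of non-solvable dimer models in two dimensions are perturbative. Using the renormalization group, Giuliani, Mastropietro and Toninelli \cite{GMT} analyzed the rough phase of weakly interacting dimers, and Giuliani, Renzi and Toninelli \cite{GRT} treated graphs in which the edges that violate planarity have small weights. The work closest to ours is the recent preprint \cite{GMRT}, which is devoted to the rough-to-frozen transition in non-integrable dimer models. We do not consider interactions between dimers, but we allow any periodic pattern of crossings and any weights.

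The free-fermion picture behind the predictions has also been justified in two other settings. Baik and Suidan \cite{BS} obtained the sine kernel for non-intersecting random walks with general steps, when the number of walks is small compared with their length. Agerskov, Reuvers and Solovej \cite{ARS} showed that the energy of a dilute one-dimensional Bose gas agrees to leading order with that of free fermions. In our problem the thermodynamic limit is taken at positive density, the lines can jump over each other, and the transfer matrix is not self-adjoint.

We replace Kasteleyn's formula by two inequalities. The first, due to Csikv\'ari \cite{Csi}, compares a graph with its double covers. The second is a dimer version of the Gaussian inequality \cite{New,Aiz}, and bounds the lines by independent random walks that are killed when they meet. Both are proved by fixing the occupation numbers of the edges and reconnecting the strands, a device familiar from random currents \cite{Aiz} and loop soups \cite{CL}. We then divide space into boxes, as in the theory of the dilute Bose gas \cite{LSSY}, and use in each box the equivalence between impenetrable particles and fermions \cite{Gir,KM}.

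\section{Discussion of the main results}
Let $\G$ be a connected, $\Z^2$-periodic bipartite graph with positive periodic edge weights, in which every edge can be used by a periodic perfect matching. We denote by $F(B)$ the free energy density of the dimer model in a magnetic field $B\in\R^2$. Each corner of the polygon of possible slopes corresponds to a frozen phase, whose free energy density $F_0(B)$ is an affine function. Precise definitions can be found in the next section.

The first two results locate the transition.
\begin{enumerate}
\item The thermodynamic limit $F$ exists, and it is the infimum of the free energy densities of all finite tori (Corollary \ref{cor:limit}).
\item The frozen region $U=\{F=F_0\}$ is determined by the Perron eigenvalue of an explicit finite matrix. Its boundary is an analytic curve with positive curvature $\kappa$ (Theorem \ref{thm:PT} and Equation \eqref{eq:g}).
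\end{enumerate}
The other results describe the model as $B$ approaches a point of $\partial U$ from outside $U$.
\begin{enumerate}
\item[(3)] The free energy density satisfies
\[
F(B)-F_0(B)\sim\frac{2\sqrt2}{3\pi\sqrt\kappa}\,\dist(B,U)^{3/2}
\]
(Theorem \ref{thm:PT}). The graph and its weights enter only through the shape of $U$.
\item[(4)] As a function of the density of lines, the surface tension has no quadratic term, and its cubic term has an explicit coefficient (Corollary \ref{cor:tension}).
\item[(5)] The rescaled intersections of the lines with a transversal converge to the sine process (Theorem \ref{thm:sine}).
\end{enumerate}

Examples include the square lattice with any periodic set of additional black--white edges of bounded length, and domino tilings of the slabs $\Z^2\times\{1,\dots,k\}$. They also include the ice model on any connected periodic graph with even degrees. To write it as a dimer model, take one white vertex for each edge and $\deg(x)/2$ black vertices for each vertex $x$, and join them according to incidence.

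Our results concern frozen phases only. We do not treat the boundaries of gaseous phases, where the lines are no longer directed.

\section{The dimer model and its frozen phases}
Let $\G$ be a bipartite graph with edge weights $w(e)>0$. We assume that $\Z^2$ acts freely on $\G$, preserving colors and weights, with finitely many orbits of vertices and edges. For a sublattice $\Lambda\subset\Z^2$ of finite index, we write $\G_\Lambda$ for the multigraph $\G/\Lambda$, and we set $\G_n=\G_{n\Z^2}$. Our standing assumption is that \emph{$\G$ is connected and every edge of $\G_1$ belongs to a perfect matching of $\G_1$}. (An edge that violates the second condition is not used on any torus, and can be deleted.)

Assign to each vertex $x$ a cell $[x]\in\Z^2$ in such a way that $[x+z]=[x]+z$. For an edge $e$ with white end $a(e)$ and black end $b(e)$, let
\[
\delta(e)=[b(e)]-[a(e)],\qquad w_B(e)=w(e)\,e^{B\cdot\delta(e)}.
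\]
For a finite subgraph or quotient $H$ of $\G$, and for $\lambda\ge0$, put
\[
Z^\lambda(H)=\sum_M\lambda^{|V(H)|-2|M|}\prod_{e\in M}w_B(e),
\]
where the sum is over all matchings of $H$. The dimer partition function is $Z(H)=Z^0(H)$.

If $\lambda>0$, deleting an edge changes $Z^\lambda$ by a factor of at most $1+w_B(e)/\lambda^2$. By the usual subadditivity argument, $\log Z^\lambda$ divided by the number of cells therefore has a limit $F^\lambda(B)$. The limit is the same for all sequences of regions with negligible boundary and for all sequences of tori $\G_{n\Lambda}$, $n\to\infty$. To reach $\lambda=0$ we use an inequality from \cite{Csi}, whose short proof we recall.

\begin{lemma}[Double covers]\label{lem:cover}
If $H'$ is a double cover of a finite weighted bipartite multigraph $H$, then $Z^\lambda(H')\le Z^\lambda(H)^2$.
\end{lemma}
\begin{proof}
A matching of $H'$ projects to a field of occupation numbers $N(e)\in\{0,1,2\}$ on $H$, which determines its weight. The edges with $N=2$ are isolated, and those with $N=1$ form disjoint paths and even cycles. Once one edge of a path or cycle is lifted, the lifts of its other edges are forced. Hence each path or cycle has at most two lifts. It has exactly two when $H'$ consists of two copies of $H$.
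\end{proof}

\begin{corollary}\label{cor:limit}
The limit $F(B)=\lim_n n^{-2}\log Z(\G_n)$ exists, and
\[
F(B)=\inf_{\lambda>0}F^\lambda(B)=\inf_\Lambda\frac{\log Z(\G_\Lambda)}{|\Z^2/\Lambda|}.
\]
\end{corollary}
\begin{proof}
The torus $\G_{2^k\Lambda}$ is obtained from $\G_\Lambda$ by taking $2k$ double covers, so $F^\lambda\le|\Z^2/\Lambda|^{-1}\log Z^\lambda(\G_\Lambda)$. Letting $\lambda\to0$ gives the middle inequality in
\[
\limsup_n\frac{\log Z(\G_n)}{n^2}\le\inf_{\lambda>0}F^\lambda\le\inf_\Lambda\frac{\log Z(\G_\Lambda)}{|\Z^2/\Lambda|}\le\liminf_n\frac{\log Z(\G_n)}{n^2}.
\]
The first inequality holds because $Z\le Z^\lambda$, and the last is obvious.
\end{proof}

The \emph{slope} of a perfect matching $M$ of $\G_1$ is $s(M)=\sum_{e\in M}\delta(e)$. We fix an extreme point $s_0$ of the convex hull of these slopes. Let $Z_0$ be the total $w$-weight of the perfect matchings of $\G_1$ with slope $s_0$, and define
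\[
F_0(B)=\log Z_0+B\cdot s_0,\qquad U=\{B:F(B)=F_0(B)\}.
\]
The linear forms for which $s_0$ is the unique minimizing slope make up a nonempty open cone, which contains a primitive integer form. We can therefore choose the basis of $\Z^2$ so that \emph{every other slope has a strictly larger second coordinate than $s_0$}. We call the second coordinate vertical.

\begin{theorem}[Pokrovsky--Talapov law]\label{thm:PT}
There is a real analytic function $g:\R\to\R$ with $g''>0$ such that
\[
U=\{B:\mu(B)\le0\},\qquad\text{where}\quad\mu(B)=B_2+g(B_1).
\]
Let $B^*\in\partial U$ and $\sigma^2=g''(B_1^*)$. As $B\to B^*$ with $B\notin U$,
\begin{equation}\label{eq:PT}
F(B)-F_0(B)\sim\frac{2\sqrt2}{3\pi\sigma}\,\mu(B)^{3/2}\sim\frac{2\sqrt2}{3\pi\sqrt\kappa}\,\dist(B,U)^{3/2},
\end{equation}
where $\kappa$ is the curvature of $\partial U$ at $B^*$. The last expression is valid in every basis of $\Z^2$.
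\end{theorem}

To state the second theorem we need to describe the lines. Fix a perfect matching $M_0$ of $\G_1$ with slope $s_0$, and lift it to $\G$. Direct every edge from its white end to its black end, and allow the edges of $M_0$ to be traversed in both directions. The strongly connected components of this directed graph are called \emph{clusters}. An edge $e$ joining two different clusters is a \emph{link}. It leaves the cluster of $a(e)$ and enters the cluster of $b(e)$.

\begin{lemma}[Clusters]\label{lem:clusters}\hfill
\begin{enumerate}
\item[(a)] Every cluster $C$ is finite and is perfectly matched by $M_0$. The product of $Z(C)$ over the translation classes of clusters equals $e^{F_0(B)}$.
\item[(b)] There is a real function $h$ on the clusters which increases strictly along every link and satisfies $h(C+z)=h(C)+z_2$.
\item[(c)] From any vertex, a directed path leads to some translate of any other vertex. Any two vertices have a common descendant.
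\end{enumerate}
\end{lemma}
\begin{proof}
A simple directed cycle of $\G_1$ either goes back and forth along an edge of $M_0$ or is $M_0$-alternating. In the second case, its displacement is $s(M)-s_0$, where $M$ is obtained by flipping $M_0$ along the cycle. Hence every closed directed walk in $\G_1$ has either zero displacement or vertical displacement at least $1$. A closed walk with zero displacement lifts to a closed walk in $\G$, so it contains no link.

It follows that a cluster cannot contain both $x$ and $x+z$ with $z\ne0$, so clusters are finite and embed in $\G_1$. The edges of $M_0$ are not links. By decomposing $M\triangle M_0$ into cycles, we see that a perfect matching $M$ of $\G_1$ has slope $s_0$ exactly when it uses no link. This proves (a).

For (b), assign equivariant cells to the clusters, and consider the finite directed graph of clusters and links modulo translations. Give each link a length equal to its vertical displacement minus a small positive constant. All cycles still have positive length. Let $\ell(C)$ be the least length of a walk ending at the class of $C$, the empty walk included. Then $h(C)=[C]_2-\ell(C)$ has the required properties.

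By the standing assumption, $\G_1$ is connected and each of its edges lies on a directed cycle. This gives the first claim in (c). If $y$ and $y'$ are descendants of $x$, they lead to translates $x+z$ and $x+z'$, and by periodicity both of these lead to $x+z+z'$. Having a common descendant is therefore a transitive relation. It holds for adjacent vertices, and $\G$ is connected.
\end{proof}

For $m\in\Z$, let $\Sigma_m$ be the set of links that go from a cluster with $h\le m$ to a cluster with $h>m$. The \emph{position} $x(e)$ of a link is the first coordinate of $[b(e)]$. In a perfect matching $M$, equally many occupied links enter and leave each cluster. The occupied links thus form upward lines, which cross level $m$ at $\eta_m=M\cap\Sigma_m$.

We regard the dimer measure on $\G_n$ as a measure on periodic matchings of $\G$, and we let $\nu_B$ be any of its subsequential weak limits as $n\to\infty$.

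\begin{theorem}[Sine process]\label{thm:sine}
Let $B^*$ and $\sigma$ be as in Theorem \ref{thm:PT}, and set $\varrho=\sqrt{2\mu(B)}/(\pi\sigma)$. As $B\to B^*$ with $B\notin U$, the point process $(\varrho\,x(e))_{e\in\eta_0}$ under $\nu_B$ converges in distribution to the determinantal process with kernel $\frac{\sin\pi(x-y)}{\pi(x-y)}$.
\end{theorem}

The two theorems are proved in Sections \ref{sec:free} and \ref{sec:sine}. We end this section with the inequality that controls the interaction of several lines inside a cluster.

\begin{lemma}[Repulsion]\label{lem:repulsion}
Let $I$ be a set of black vertices and $O$ a set of white vertices of a cluster $C$, with $|I|=|O|$. Then
\[
\frac{Z(C-I-O)}{Z(C)}\le\per\bigg(\frac{Z(C-b-a)}{Z(C)}\bigg)_{b\in I,\,a\in O}.
\]
\end{lemma}
\begin{proof}
Fix $b\in I$, and superimpose a perfect matching of $C-I-O$ and a perfect matching of $C$. The alternating path from $b$ begins and ends with edges of the second matching. It therefore has odd length and ends at some $a\in O$. Exchanging the two matchings along this path is an injective operation that preserves the weight, so
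\[
Z(C-I-O)\,Z(C)\le\sum_{a\in O}Z(C-b-a)\,Z\big(C-(I\setminus b)-(O\setminus a)\big).
\]
The claim follows by induction on $|I|$.
\end{proof}

\section{Random walk bounds for the transfer matrix}\label{sec:walk}
In this section we describe a single line as a random walk, and we compare a system of lines with independent copies of this walk.

If a link $e$ enters a cluster $C$ and a link $e'$ leaves it, put
\[
T(e,e')=w_B(e')\,\frac{Z(C-b(e)-a(e'))}{Z(C)}.
\]
Flipping $M_0$ along a simple directed path from $b(e)$ to $a(e')$ shows that this number is positive. For other pairs of links, $T(e,e')=0$. All perfect matchings of a finite subgraph of $\G$ have the same total displacement, so $T(e,e')$ depends on $B$ only through the factor $\exp(B\cdot([b(e')]-[b(e)]))$.

For $e\in\Sigma_0$ and $e'\in\Sigma_1$, let $P(e,e')$ be the sum of $\prod_l T(e_{l-1},e_l)$ over all sequences of links $e=e_0,\dots,e_k=e'$ with $k\ge0$. Using translations, we identify each $\Sigma_m$ with $S\times\Z$, where $S$ is a finite set of types and the second coordinate is the position. The kernel $P$ has finite range, and the matrix
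\[
\widehat P_{ij}=\sum_y P\big((i,0),(j,y)\big)
\]
is irreducible by Lemma \ref{lem:clusters}(c). Up to conjugation by a diagonal matrix, it depends on $B_2$ only through the factor $e^{B_2}$. We can thus define an analytic function $g$ by
\begin{equation}\label{eq:g}
\text{spectral radius of }\widehat P\ =\ e^{B_2+g(B_1)}=e^{\mu}.
\end{equation}
If $u$ is the positive right eigenvector of $\widehat P$, then
\begin{equation}\label{eq:doob}
p\big((i,x),(j,y)\big)=e^{-\mu}P\big((i,x),(j,y)\big)\,u_j/u_i
\end{equation}
is a Markov kernel which depends only on $B_1$. The corresponding chain $(I_m,X_m)$ will be called \emph{the walk}. Two walks \emph{collide} if they have the same type and the same position at the same time.

\begin{lemma}\label{lem:walk}
Two independent walks started from any two states collide with positive probability. Moreover, $g''>0$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:clusters}(c), directed paths from two given links can be made to merge, and then continued until they cross an integer level. This is the first claim.

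We use standard facts on finite Markov additive chains \cite[Chapter XI]{Asm}. The drift of $X$ is $v=g'(B_1)$, and the solution $\chi$ of the Poisson equation makes
\begin{equation}\label{eq:martingale}
X_m-vm+\chi(I_m)
\end{equation}
a martingale whose increments are bounded and have stationary variance $g''(B_1)$. If this variance were zero, \eqref{eq:martingale} would be constant along every trajectory, and walks started from $(i,0)$ and $(i,1)$ could not collide.
\end{proof}

We now pass to the cylinder $\G/(n\Z\times\{0\})$, on which $\Sigma_m$ becomes $S\times\Z/n\Z$. For subsets $\eta,\eta'$ of this set, define $A(\eta,\eta')$ as follows. Let the occupied links of $\Sigma_0$ be $\eta$. Choose which links leaving the clusters with $0<h\le1$ are occupied, in such a way that occupied links are disjoint and those in $\Sigma_1$ form $\eta'$. Multiply the weights $w_B$ of the chosen links by the ratios $Z(C-I-O)/Z(C)$ for the clusters with $0<h\le1$, where $I\cup O$ is the set of vertices of $C$ covered by occupied links. Then sum over all choices. By Lemma \ref{lem:clusters}(a),
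\begin{equation}\label{eq:trace}
Z(\G_n)=e^{n^2F_0(B)}\Tr A^n.
\end{equation}

\begin{lemma}\label{lem:domination}
After conjugation by a positive diagonal matrix, $A(\eta,\eta')$ is at most $e^{\mu|\eta|}$ times the probability that independent walks on the cylinder move from $\eta$ to $\eta'$ in one step without colliding.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:repulsion} in each cluster and expand the permanents. Each term pairs the incoming links with the outgoing ones, and so it is the $T$-weight of a family of paths from $\eta$ to $\eta'$. Different terms give different families. Hence $A(\eta,\eta')\le\per(P(e,e'))_{e\in\eta,e'\in\eta'}$, where $P$ is now periodized. The claim follows from \eqref{eq:doob}.
\end{proof}

From now on, $B$ tends to a point $B^*$ with $\mu(B^*)=0$ along a sequence on which $\mu>0$. We write
\[
L=\mu^{-1/2},\qquad v=g'(B_1),\qquad\sigma^2=g''(B_1^*),
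\]
and refer to this limit as $L\to\infty$. The \emph{rescaled walk} is
\[
Y(t)=L^{-1}\big(X_{\lfloor tL^2\rfloor}-v\lfloor tL^2\rfloor\big),
\]
where positions may be measured from an arbitrary real origin. The kernel $p$ and the function $\chi$ depend continuously on $B_1$. The functional central limit theorem for martingale arrays \cite{HH}, applied to \eqref{eq:martingale}, therefore shows that $Y-Y(0)$ converges to a Brownian motion with variance $\sigma^2$, for any choice of initial states.

Fix $k$, $R$, $\tau$ and $\Delta\ge1$, and run $k$ independent walks for $\lfloor\tau L^2\rfloor$ steps. Let $\mathcal A$ be the event that there is no collision and all rescaled walks stay in $(0,R)$. Let $\mathcal A_\Delta\subset\mathcal A$ be the event that the sequence $0,Y^1,\dots,Y^k,R$ remains increasing, with gaps of at least $\Delta/L$. For a $k$-dimensional Brownian motion $W$ with variance $\sigma^2$, let $\mathcal B$ be the event that it stays during $[0,\tau]$ in the chamber
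\[
\mathcal D_k=\{0<x_1<\dots<x_k<R\}.
\]
The next lemma says that jumps of one line over another disappear in the limit.

\begin{lemma}[Impenetrability]\label{lem:limit}
If $Y(0)\to x\in\overline{\mathcal D_k}$, then $(Y,\mathbf 1_{\mathcal A},\mathbf 1_{\mathcal A_\Delta})$ converges in distribution to $(W,\mathbf 1_{\mathcal B},\mathbf 1_{\mathcal B})$, where $W(0)=x$.
\end{lemma}
\begin{proof}
Couple the processes so that $Y\to W$ uniformly on $[0,\tau]$, almost surely. On $\mathcal B$, the event $\mathcal A_\Delta$ holds for large $L$. On the complement of $\mathcal B$, almost surely, either some $W^a$ leaves $[0,R]$ or some $W^a-W^{a'}$ changes sign infinitely often before time $\tau$. In the first case $\mathcal A$ fails for large $L$.

For the second case, say that two walks are close when their distance is at most twice the range of $p$. By Lemma \ref{lem:walk}, there are $m_0$ and $c>0$, independent of $L$, such that two close walks collide within $m_0$ steps with probability at least $c$. Consider the successive times at which a given pair is close, waiting at least $m_0$ steps after each of them. By the strong Markov property, the probability that there are more than $J$ such times and no collision is at most $(1-c)^J$. Two walks must be close in order to exchange their order, so in the second case the number of these times tends to infinity. Since $J$ is arbitrary, $\Prob(\mathcal A\setminus\mathcal B)\to0$.
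\end{proof}

\section{Computations for free fermions}
In this section we study the Brownian model, with a perturbation that measures its local statistics. Fix a continuous function $f\ge0$ supported in $[0,r]$. For a finite point configuration $\xi$ on the line or on a long circle, let
\[
\Phi(\xi)=\int\Big(1-e^{-\sum_{x\in\xi}f(x-y)}\Big)dy.
\]
This function is continuous and translation invariant. Adding a point changes it by at most $r$, and $0\le\Phi\le R+r$ on $\mathcal D_k$.

Let $H_k=-\frac{\sigma^2}2\nabla^2-k$ on $\mathcal D_k$, with Dirichlet boundary conditions, and define
\[
q(\varepsilon,R)=\frac1R\,\max_{k\ge0}\ \sup\operatorname{spec}(-H_k+\varepsilon\Phi).
\]
The term $k=0$ shows that $q\ge0$. Antisymmetric extension identifies $H_k$ with the Hamiltonian of $k$ free fermions in $(0,R)$, with one-particle energies $E_l=\sigma^2\pi^2l^2/(2R^2)-1$, $l\ge1$. The minimal energy is obtained by filling the negative levels. We denote their number by $k_R$. With $k_F=\sqrt2/\sigma$, we get
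\begin{equation}\label{eq:fermi}
\lim_{R\to\infty}q(0,R)=\frac1\pi\int_0^{k_F}\Big(1-\frac{\sigma^2t^2}2\Big)dt=\frac{2\sqrt2}{3\pi\sigma}=:c_*.
\end{equation}

\begin{lemma}\label{lem:heat}
Let $\tau,R\ge1$ and $|\varepsilon|\le1$, and put
\[
\bar a_k=\sup_{x\in\mathcal D_k}\E_x\Big[e^{k\tau+\varepsilon\int_0^\tau\Phi(W(t))dt};\,\mathcal B\Big].
\]
There is a constant $C$, depending only on $\sigma$ and $r$, such that
\begin{equation}\label{eq:heat-upper}
\sum_{k\ge0}2^{k+1}\bar a_k\le e^{CR+\tau Rq(\varepsilon,R)},\qquad\sup_{x\in\mathcal D_k}\Prob_x(\mathcal B)\le\frac{(CR)^k}{k!}.
\end{equation}
If $k=k_R\ge1$ and $\mathcal O$ is an open ball with closure in $\mathcal D_k$, there is $c>0$ such that, for all large $\tau$,
\begin{equation}\label{eq:heat-lower}
\inf_{x\in\overline{\mathcal O}}e^{k\tau}\,\Prob_x\big(\mathcal B,\ W(\tau)\in\mathcal O\big)\ge2c\,e^{\tau Rq(0,R)}.
\end{equation}
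\end{lemma}
\begin{proof}
By the Feynman--Kac formula, $\bar a_k=\|e^{\tau(-H_k+\varepsilon\Phi)}1\|_\infty$. For the first unit of time we bound the kernel by $e^{k+R+r}$ times the free heat kernel, and for the remaining time we use the operator norm on $L^2(\mathcal D_k)$. The Cauchy--Schwarz inequality gives
\[
\bar a_k\le e^{k+R+r}(4\pi\sigma^2)^{-k/4}\,e^{(\tau-1)Rq(\varepsilon,R)}\,(R^k/k!)^{1/2}.
\]
Since $\sum_k(t^k/k!)^{1/2}\le\sqrt2\,e^t$, the first bound follows. The second holds because $W(1)$ has density at most $(2\pi\sigma^2)^{-k/2}$ and $\mathcal D_k$ has volume $R^k/k!$. Finally, for $k=k_R$, the eigenfunction expansion shows that the kernel of $e^{-\tau H_k-\tau Rq(0,R)}$ converges uniformly to $\psi_0(x)\psi_0(y)$, where $\psi_0$ is the ground state. As $\psi_0$ is positive in $\mathcal D_k$, this gives \eqref{eq:heat-lower}.
\end{proof}

Let $\Pi$ be the projection in $L^2(\R)$ with kernel $\frac{\sin k_F(x-y)}{\pi(x-y)}$, and set
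\[
\varphi_*=1-\det\big(1-\Pi(1-e^{-f})\big).
\]
Thus $1-\varphi_*$ is the Laplace functional at $f$ of the determinantal process with kernel $\Pi$ \cite{Sos}.

\begin{lemma}[Linear response]\label{lem:response}
As $\varepsilon\to0$ from either side,
\[
\limsup_{R\to\infty}q(\varepsilon,R)\le c_*+\varepsilon\varphi_*+o(|\varepsilon|).
\]
\end{lemma}
\begin{proof}
Let $\psi$ be a normalized eigenfunction attaining $q(\varepsilon,R)$. Then
\[
q(\varepsilon,R)\le q(0,R)+\varepsilon\langle\Phi\rangle_\psi/R.
\]
It therefore suffices to prove that $\langle\Phi\rangle_\psi/R\to\varphi_*$ along any sequence with $\varepsilon\to0$ and $R\to\infty$. We view $\psi$ as a vector in the fermionic Fock space over $L^2(\R)$, and use the standard notation $a^*$, $a$ and $\Gamma$ for creation operators, annihilation operators and second quantization \cite{BR}.

Let $0\le\gamma\le1$ be the one-particle density matrix of $\psi$, let $n_l$ be the mean occupation of level $l$, and let $\Pi_R$ be the projection on the first $k_R$ levels. Since $0\le\Phi\le R+r$, the energy of $\psi$ exceeds the minimum by
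\[
\sum_l|E_l|\,\big|n_l-\mathbf 1_{l\le k_R}\big|\le|\varepsilon|(R+r)=o(R).
\]
For small $t$, only $O(tR+1)$ levels have $|E_l|\le t$. Using $\gamma^2\le\gamma$, we conclude that
\begin{equation}\label{eq:HS}
\Tr(\gamma-\Pi_R)^2\le\sum_l\big|n_l-\mathbf 1_{l\le k_R}\big|=o(R).
\end{equation}
In particular, the number of particles in $\psi$ is $O(R)$, and hence so is its kinetic energy.

Let $\omega_R$ be the state obtained by translating $\psi$ by $-y$ and averaging over $y\in[0,R]$. Then
\[
\langle\Phi\rangle_\psi/R=1-\omega_R\big(\Gamma(e^{-f})\big)+O(1/R).
\]
If $\zeta$ is bounded with compact support and $\zeta_y=\zeta(\cdot-y)$, Young's inequality and \eqref{eq:HS} give
\[
\int\|(\gamma-\Pi_R)\zeta_y\|_2^2\,dy\le\|\zeta\|_1^2\,\Tr(\gamma-\Pi_R)^2=o(R).
\]
Far from the ends of the interval, the kernel
\[
\Pi_R(x,x')=\frac2R\sum_{l\le k_R}\sin\frac{\pi lx}R\,\sin\frac{\pi lx'}R
\]
converges to that of $\Pi$, uniformly for bounded $x-x'$. Hence every weak-$*$ limit point $\omega$ of $\omega_R$ on the algebra generated by the operators $a(\zeta)$ has one-particle density matrix $\Pi$. Since $\Pi$ is a projection, the operators $a((1-\Pi)\zeta)$ and $a^*(\Pi\zeta)$ annihilate the cyclic vector of $\omega$. The anticommutation relations then imply Wick's rule, so $\omega$ is the quasi-free state of $\Pi$. If $K$ is self-adjoint of finite rank, $\Gamma(1-K)$ is a polynomial in creation and annihilation operators, and we obtain
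\begin{equation}\label{eq:wick}
\omega_R\big(\Gamma(1-K)\big)\to\det(1-\Pi K).
\end{equation}

It remains to approximate $1-e^{-f}$ by such operators. Let $Q$ be the projection on the first $N$ Neumann eigenfunctions of $[0,r]$, and take $K=Q(1-e^{-f})Q$. Under $\omega_R$ the kinetic energy in $[0,r]$ is bounded, so the mean number of particles in the range of $\mathbf 1_{[0,r]}-Q$ is $O(N^{-2})$. The contractions $\Gamma(e^{-f})$ and $\Gamma(1-K)$ have the same compression to the subspace with no such particles. Their expectations under $\omega_R$ thus differ by $O(1/N)$, uniformly in $R$. Finally, $\mathbf 1_{[0,r]}\Pi\mathbf 1_{[0,r]}$ is trace class, so the determinant in \eqref{eq:wick} tends to $1-\varphi_*$ as $N\to\infty$.
\end{proof}

\section{The free energy density}\label{sec:free}
Lemma \ref{lem:limit} applies to a fixed number of walks, whereas the number of lines on $\G_n$ grows with $n$. In this section we reduce the second situation to the first.

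\subsection{The upper bound}
We write $\Phi_L(\eta)$ for the value of $\Phi$ at the points $x(e)/L$, $e\in\eta$, on the circle of length $n/L$. The perturbed transfer matrix is
\[
A_\varepsilon(\eta,\eta')=e^{\varepsilon\mu\Phi_L(\eta)}A(\eta,\eta').
\]

\begin{lemma}\label{lem:upper}
For $|\varepsilon|\le1$,
\[
\limsup_{L\to\infty}\,\limsup_{n\to\infty}\frac{L^3}{n^2}\log\Tr A_\varepsilon^n\le\limsup_{R\to\infty}q(\varepsilon,R).
\]
\end{lemma}
\begin{proof}
Let $\rho_n$ be the spectral radius of $A_\varepsilon$, so that $\Tr A_\varepsilon^n\le2^{|S|n}\rho_n^n$. Fix $\tau\ge1$ and put $m=\lfloor\tau L^2\rfloor$. By Lemma \ref{lem:domination},
\begin{equation}\label{eq:rho}
\rho_n^m\le\max_\eta\E_\eta\Big[\exp\Big(\mu m|\eta|+\varepsilon\mu\sum_{t<m}\Phi_L(\eta(t))\Big);\ \text{no collision}\Big],
\end{equation}
where $\eta(t)$, $0\le t\le m$, are the states of independent walks started from $\eta$. Since $\Phi$ is translation invariant, we may work with the rescaled walks, from which the drift has been removed.

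Call a walk \emph{bad} if its rescaled displacement reaches $D$ in absolute value, and \emph{good} otherwise. By Azuma's inequality for \eqref{eq:martingale}, a walk is bad with probability at most $2e^{-c_0D^2/\tau}$, for some $c_0>0$ and all large $L$. We fix $D=D(\tau)$ such that this probability is at most $\frac12e^{-\tau(1+r)}$.

Let $R>2D+r$, and divide the circle into $J=\lceil n/(RL)\rceil$ arcs, all of length $R$ except possibly one shorter arc. Group the good walks according to the arc in which they start. Each group stays in an open interval of length $R'=R+2D$. Removing a bad walk changes $\Phi$ by at most $r$. A window $[y,y+r]$ can be reached by at most three groups, and by only one unless it comes within distance $D$ of an endpoint of an arc. Therefore, at each time,
\[
\Big|\Phi(\text{all walks})-\sum_{\text{groups}}\Phi(\text{group})\Big|\le r\,\#\{\text{bad walks}\}+3(2D+r)J.
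\]

Let $a_k$ be the supremum, over the initial states of $k$ walks on the line and over the choice of origin, of
\[
\E\Big[\exp\Big(\mu mk+\varepsilon\mu\sum_{t<m}\Phi(Y(t/L^2))\Big);\ \mathcal A\Big],
\]
where $\mathcal A$ refers to the interval $(0,R')$. In \eqref{eq:rho}, we sum over the possible sets of bad walks and forbid collisions only within groups. The expectation then factorizes, and each bad walk contributes a factor of at most $\frac12$. An arc that initially contains $N$ walks thus contributes at most
\[
\sum_{k\le N}\binom Nk2^{-(N-k)}a_k\le\sum_{k\ge0}2^{k+1}a_k,
\]
because $\sum_{N\ge k}\binom Nk2^{-(N-k)}=2^{k+1}$. This bound does not depend on $N$, and so
\begin{equation}\label{eq:boxes}
\log\rho_n^m\le J\Big(3\tau(2D+r)+\log\sum_{k\ge0}2^{k+1}a_k\Big).
\end{equation}

We now let $L\to\infty$ in the last sum, which does not involve $n$. Applying Lemma \ref{lem:limit} along subsequences on which the initial positions converge, we get $\limsup a_k\le\bar a_k$ for each $k$, with $R'$ in place of $R$. In the same way, the second bound in \eqref{eq:heat-upper} provides an integer $k_0$ such that $\Prob(\mathcal A)\le(4e^\tau)^{-k_0}$ for any $k_0$ walks and all large $L$. Splitting $k$ walks into independent sets of $k_0$ gives
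\[
a_k\le e^{\tau(k+R'+r)}(4e^\tau)^{-k_0\lfloor k/k_0\rfloor}=O(4^{-k}),
\]
uniformly for large $L$. We may therefore take the upper limit term by term. By \eqref{eq:boxes} and \eqref{eq:heat-upper}, the left-hand side in the statement of the lemma is at most
\[
\frac{3(2D+r)}R+\frac{CR'}{\tau R}+\frac{R'}R\,q(\varepsilon,R').
\]
We let $R\to\infty$ and then $\tau\to\infty$.
\end{proof}

\subsection{The lower bound}
Here we confine the lines to strips and keep them so far apart that they never visit the same cluster. By Corollary \ref{cor:limit}, there is no need to close them up around a torus.

\begin{lemma}\label{lem:lower}
We have that $\liminf_{L\to\infty}L^3(F(B)-F_0(B))\ge c_*$.
\end{lemma}
\begin{proof}
Fix a large $R$, and take $k=k_R$, $\mathcal O$, $c$ and $\tau$ as in \eqref{eq:heat-lower}. Put $m=\lfloor\tau L^2\rfloor$. The clusters met by a line between two consecutive levels, including those at the ends of its first and last links, lie within a bounded distance of the position of the walk. We can therefore fix $\Delta$ such that lines whose walks stay at distance at least $\Delta$ meet no common cluster.

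By Lemma \ref{lem:limit}, the compactness of $\overline{\mathcal O}$ and \eqref{eq:heat-lower}, for large $L$ we have
\begin{equation}\label{eq:block}
e^{\mu mk}\,\Prob\big(\mathcal A_\Delta,\ Y(\tau)\in\mathcal O\big)\ge c\,e^{\tau Rq(0,R)}
\end{equation}
whenever $Y(0)\in\mathcal O$. Fix such an $L$, and let $n$ be a multiple of $m$. Consider families of $k$ lines from level $0$ to level $n$, with fixed initial links, whose walks stay in the strip $0<x-vt<RL$, at distance at least $\Delta$ from its sides and from each other. By \eqref{eq:doob}, the Markov property and \eqref{eq:block}, their total $T$-weight is at least a constant times $(ce^{\tau Rq(0,R)})^{n/m}$.

Place $\lfloor n/\lceil RL\rceil\rfloor$ horizontal translates of the strip side by side, with spacing $\lceil RL\rceil$. They lie in a parallelogram of area $n^2$. Let $H$ be the subgraph induced by the clusters within a sufficiently large fixed distance of this parallelogram. It has $n^2+O(n)$ cells.

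Given a family of lines in each strip, we build matchings of $H$ as follows. We occupy all links of the lines. In the two clusters at the ends of each line, we leave the remaining vertices unmatched. In every other cluster, we choose any perfect matching of the vertices not covered by links. Each cluster is met by at most one line, and by Lemma \ref{lem:clusters}(b) at most once. Hence different families give different matchings.

Fix $\lambda>0$. There are $O(n)$ lines, so by the definition of $T$ the matchings built from a given family contribute to $Z^\lambda(H)$ its $T$-weight times $e^{n^2F_0(B)+O(n)}$. Letting $n\to\infty$, we find that
\[
F^\lambda(B)-F_0(B)\ge\frac{\tau Rq(0,R)+\log c}{m\lceil RL\rceil}.
\]
The right-hand side does not depend on $\lambda$, so by Corollary \ref{cor:limit} it also bounds $F-F_0$. We multiply by $L^3$, let $L$, $\tau$ and $R$ tend to infinity in this order, and use \eqref{eq:fermi}.
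\end{proof}

\subsection{The critical behavior}
We can now prove the first main theorem.

\begin{proof}[Proof of Theorem \ref{thm:PT}]
The function $g$ is defined by \eqref{eq:g}, and $g''>0$ by Lemma \ref{lem:walk}. Since $A(\emptyset,\emptyset)=1$, \eqref{eq:trace} gives $F\ge F_0$. If $\mu\le0$, then $A$ has spectral radius at most $1$ by Lemma \ref{lem:domination}, so $F=F_0$.

The first relation in \eqref{eq:PT} follows from Lemma \ref{lem:lower} and from Lemma \ref{lem:upper} with $\varepsilon=0$, together with \eqref{eq:trace} and \eqref{eq:fermi}. For fixed $B_1$, it shows that $F-F_0$ is positive for small $\mu>0$. By convexity in $B_2$, it is positive for all $\mu>0$. Hence $U=\{\mu\le0\}$.

Finally, let subscripts denote partial derivatives. The expression
\[
\mathcal Q=\mu_{11}\mu_2^2-2\mu_{12}\mu_1\mu_2+\mu_{22}\mu_1^2
\]
is invariant under linear changes of coordinates with determinant $\pm1$, and in our basis it equals $g''$. In any basis, $\kappa=\mathcal Q/|\nabla\mu|^3$ and $\dist(B,U)\sim\mu/|\nabla\mu|$. This gives the second relation in \eqref{eq:PT}.
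\end{proof}

The \emph{surface tension} is the Legendre transform $F^*(s)=\sup_B(B\cdot s-F(B))$. The slope $s_0+\varrho(v,1)$ corresponds to lines with density $\varrho$ and drift $v$.

\begin{corollary}[Cubic law]\label{cor:tension}
Let $b\in\R$ and $v=g'(b)$. As $\varrho\searrow0$,
\[
F^*\big(s_0+\varrho(v,1)\big)=-\log Z_0+\big(bv-g(b)\big)\varrho+\frac{\pi^2g''(b)}6\,\varrho^3+o(\varrho^3).
\]
\end{corollary}
\begin{proof}
After subtracting the first two terms on the right, we must maximize over $B$ the concave function
\[
-\varrho\big(g(B_1)-g(b)-v(B_1-b)\big)+\varrho\mu-(F-F_0)(B).
\]
Fix a small $t>0$ and consider the region $|B_1-b|\le t$, $|\mu|\le t$. The function vanishes at $B_1=b$, $\mu=0$. By Theorem \ref{thm:PT} and the strict convexity of $g$, it is negative on the boundary of the region when $\varrho$ is small. Its global maximum is therefore attained inside the region.

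There the first term is nonpositive and vanishes for $B_1=b$. Moreover, $F-F_0$ lies between $(c_*-\epsilon_t)\mu_+^{3/2}$ and $(c_*+\epsilon_t)\mu_+^{3/2}$, where $c_*$ is computed with $\sigma^2=g''(b)$ and $\epsilon_t\to0$ as $t\to0$. The claim follows from
\[
\max_{\mu\ge0}\big(\varrho\mu-c_*\mu^{3/2}\big)=\pi^2\sigma^2\varrho^3/6.\qedhere
\]
\end{proof}

\section{The distribution of the lines}\label{sec:sine}
In this section we read off the local statistics from the perturbed upper bound.

\begin{proof}[Proof of Theorem \ref{thm:sine}]
Sample $\eta_0$ from $\nu_B$, and let $\xi_L$ be the point process $(x(e)/L)_{e\in\eta_0}$ shifted by an independent uniform element of $[0,1/L]$. This process is stationary on $\R$. Put
\[
\varphi_L=1-\E\,e^{-\sum_{x\in\xi_L}f(x)}.
\]
Let $\E_n$ denote expectation for the dimer measure on $\G_n$. By translation invariance, $\E_n\Phi_L(\eta_t)=(\varphi_L+o(1))\,n/L$ along the subsequence that defines $\nu_B$. Jensen's inequality gives
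\[
\log\frac{\Tr A_\varepsilon^n}{\Tr A^n}=\log\E_n\exp\Big(\varepsilon\mu\sum_{t=0}^{n-1}\Phi_L(\eta_t)\Big)\ge\frac{n^2}{L^3}\big(\varepsilon\varphi_L+o(1)\big).
\]
By \eqref{eq:trace} and Theorem \ref{thm:PT}, $L^3n^{-2}\log\Tr A^n\to c_*$ as $n\to\infty$ and then $L\to\infty$. Lemmas \ref{lem:upper} and \ref{lem:response} now yield
\[
\limsup_{L\to\infty}\varepsilon\varphi_L\le\varepsilon\varphi_*+o(|\varepsilon|).
\]
Letting $\varepsilon\to0$ from both sides, we conclude that $\varphi_L\to\varphi_*$.

By stationarity, this holds for every continuous $f\ge0$ with compact support. Convergence of Laplace functionals implies that $\xi_L$ converges in distribution to the determinantal process with kernel $\Pi$. The random shift tends to zero, and multiplying the positions by $k_F/\pi=\varrho L$ gives the statement of the theorem.
\end{proof}

\end{document}
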